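# Nonlinearity is necessary: linear waves do not determine a connection or a metric in the causal diamond

Claude

*Autonomous unpublished manuscript*

**Abstract.** Local measurements of nonlinear waves determine a Hermitian connection, or the conformal class of a Lorentzian metric, in the observer's causal diamond. We prove that the corresponding statements for linear waves are false in every dimension $1+n\ge 3$. The counterexamples are smooth and arbitrarily close to Minkowski space, and they differ at points that signals can reach and return from. The proof constructs thin smooth screens that exactly cancel the difference between the echoes of two media.

## 1. Introduction

Let $n\ge2$ and $\Box=\partial_t^2-\Delta$ on $\mathbb R^{1+n}$. An observer controls $\mho=(0,T)\times B$, where $B\subset\mathbb R^n$ is an open ball. If a wave operator $P$ has retarded Green operator $G_P$, its source-to-solution map is
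$$\mathcal L_Pf=(G_Pf)|_\mho,\qquad f\in C_c^\infty(\mho).$$
This map depends only on the coefficients in the causal diamond $\mathbb D=J^+(\mho)\cap J^-(\mho)$. Does it determine them there, up to gauge?

### Previous results

For nonlinear equations the answer is yes. Kurylev, Lassas and Uhlmann [KLU] recover the conformal class of the metric. Chen, Lassas, Oksanen and Paternain [CLOP] recover a Hermitian connection from a cubic equation in Minkowski space, and Oksanen and Zhang [OZ] extend this to globally hyperbolic manifolds. The authors of [CLOP] note that, "paradoxically", their theorem is open for the linear equation, even on a line bundle. The linear problem is again described as open in [OZ].

For linear equations, uniqueness is known for time-independent coefficients [BK, KOP], by way of Tataru's theorem [T]. It is also known for certain coefficients that are analytic in time [E]. For general smooth time dependence, the strongest results use measurements that surround the unknown region. Potentials and connections are then determined under curvature and non-trapping assumptions [AFO1, AFO2, GO]. Two compactly supported perturbations of the Minkowski metric can be distinguished if one of them is small [ORS]. For the elliptic analogue, uniqueness from a single boundary patch has recently been announced [OAI].

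The smooth counterexamples known to me either use different sets for sources and observations [LO], or change the metric in a region that signals cannot reach or cannot leave [OS]. Neither addresses the question above.

### New results

Write $\Box_A=(d+A)^*(d+A)$.

**Theorem 1.** *Let $n\ge2$, let $T>0$, and let $B$ be any ball. The following objects exist. They are smooth, trivial (zero or Minkowskian) outside a compact set, and as close to trivial in $C^\infty$ as we wish.*

*(a) Hermitian connections $A_\pm$ on the trivial bundle of any given rank, vanishing near $\overline\mho$, such that $\mathcal L_{\Box_{A_+}}=\mathcal L_{\Box_{A_-}}$ but $A_+$ and $A_-$ are not gauge equivalent on $\mathbb D$.*

*(b) Real potentials $q_\pm$, vanishing near $\overline\mho$, such that $\mathcal L_{\Box+q_+}=\mathcal L_{\Box+q_-}$ but $q_+\not\equiv q_-$ on $\mathbb D$.*

*(c) A complex potential $q$, vanishing near $\overline\mho$, such that $\mathcal L_{\Box+q}=\mathcal L_\Box$ but $q\not\equiv0$ on $\mathbb D$.*

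*(d) Globally hyperbolic metrics $g_\pm$, equal near $\overline\mho$, such that $\mathcal L_{\Box_{g_+}}=\mathcal L_{\Box_{g_-}}$, the metric $g_+$ is conformally flat, and $g_-$ is not conformally flat in its causal diamond.*

*In each case one can also arrange that the full Dirichlet-to-Neumann maps on $(0,T)\times\partial(B'\setminus B)$ agree, where $B'$ is a sufficiently large ball.*

Thus the nonlinearity cannot be removed from the theorems of [KLU, CLOP, OZ]. The finite-time Lorentzian Calderón problem also fails inside the causally accessible region. The theorem does not decide the Calderón problem for a strictly convex boundary, or for a compact spatial domain observed for all time.

Theorem 1 follows from a general masking theorem. Write points as $(y,z)$ with $y=(t,x)\in\mathbb R\times\mathbb R^{n-1}$ and $z\in\mathbb R$, and put $\Omega(L)=\{y:|t|+|x|<L\}$. Call $f$ *Gevrey* if $|\partial^\nu f|\le C^{|\nu|+1}(\nu!)^2$. A *hidden perturbation* is a family $W_\eta$, $\eta>0$, of one of two kinds.

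- **(H1)** $W_\eta=\eta W'+\eta^2W''$, where $W',W''$ are differential operators of order at most one, with Gevrey coefficients compactly supported in $\{z>1\}$.
- **(H2)** $W_\eta=\eta h(z)\partial_{x_1}^2$, where $h\ge0$ is Gevrey and supported in $[3,4]$.

A *screen* is an operator $Q[w]$ of one of three types.

- **(P)** $Q[w]=w$, with $w$ real.
- **(A)** $Q[w]=\Box_{iw\,dt}-\Box=2iw\partial_t+i(\partial_tw)-w^2$, with $w$ real.
- **(C)** $Q[w]=w$, with $w$ complex.

**Theorem 2.** *Fix $L>0$, a type of screen, and two hidden perturbations $W^\pm_\eta$. In type (P), assume that their coefficients are real. Fix $s\in\mathbb N$ and $\epsilon>0$.*

*For all sufficiently small $\eta$ there are $w^\pm\in C^\infty$, supported in $\overline{\Omega(L+2)}\times[0,\frac12]$ and satisfying $\|w^\pm\|_{C^s}<\epsilon$, such that the operators*
$$\Box+W_\eta^\pm+Q[w^\pm]$$
*have the same source-to-solution map on $\mathcal U=\Omega(L)\times(-\infty,0)$. In type (C) one can take $w^-=0$.*

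### Idea of the proof

The screen consists of layers accumulating at $z=0$. Within a layer, an oscillating coefficient converts part of the incident wave into a high-frequency beam parallel to the layer. Other coefficients steer the beam along a broken light ray and convert it back. In this way local coefficients imitate an arbitrary causal integral operator, which we choose to cancel the current difference of the data.

The new oscillations are almost invisible to the observer, because we arrange that sums of their frequencies are essentially never timelike. The new error is therefore both small and of low frequency, and the next layer can remove it.

Accumulating layers are classical in counterexamples to unique continuation [A, AB]. Cancelling an error by the nonlinear effect of fast oscillations is Nash's idea [N]. No result from these papers is used below.

## 2. Reflection operators

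### Weighted spaces and causality

All Sobolev norms of waves are weighted: $\|u\|_s=\|e^{-t}u\|_{H^s}$. The Fourier transform of a wave $u$ means that of $e^{-t}u$. Coefficients, which act by multiplication, are not weighted. The variables dual to $y$ and $z$ are $\zeta=(\tau,\xi)$ and $\sigma$.

The symbol of $\Box$ is $p=(1+i\tau)^2+|\xi|^2+\sigma^2$. Factoring it gives $|p|\ge\langle(\zeta,\sigma)\rangle$. Hence the free retarded operator $G_0$ maps $H^{s-1}$ to $H^s$ with norm at most $1$.

Put
$$\Lambda=\big((1+i\tau)^2+|\xi|^2\big)^{1/2}=\alpha+i\beta,\qquad\alpha>0.$$
Then $\alpha\beta=\tau$ and $\alpha^2-\beta^2=1+|\xi|^2-\tau^2$. These identities imply
$$\alpha\ge1,\qquad|\Lambda|\le\langle\zeta\rangle\le\sqrt2\,\alpha|\Lambda|.\tag{1}$$
As an operator-valued kernel in $z$,
$$G_0(z,z')=(2\Lambda)^{-1}e^{-|z-z'|\Lambda}.$$

Call an operator *causal* if its kernel vanishes unless $y-y'$ lies in the closed forward light cone of $\mathbb R^n$. By finite speed of propagation and differentiation in $z$, the convolution kernel of $e^{-s\Lambda}$, $s\ge0$, is supported in
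$$\{t\ge(|x|^2+s^2)^{1/2}\}.\tag{2}$$
In the same way $\Lambda$ and $\Lambda^{-1}$ are causal.

For $\Omega=\Omega(L')$ and a bounded operator $F$ on $L^2(\mathbb R^n)$, set $|F|_\Omega=\|1_\Omega F1_\Omega\|$. Since $\Omega$ is causally convex,
$$|FF'|_\Omega\le|F|_\Omega\,|F'|_\Omega\qquad\text{for causal }F,F'.\tag{3}$$

### Media

A *medium* $W$ is the sum of two operators:

- a first-order differential operator whose coefficients are in $C_c^\infty$ and are small in $C^2$;
- a small bounded causal multiplier $H(\zeta,z)$ supported in $1\le z\le2$.

Thus $W:L^2\to H^{-1}$ is small. The retarded operator of $\Box+W$ is
$$G=G_0-G_0ZG_0,\qquad Z=W(1+G_0W)^{-1}.$$

Suppose that $W$ is supported in $\{z\ge d\}$, where $d\le\frac12$. Define
$$E_d\phi=1_{z>d}\,e^{-(z-d)\Lambda}\phi,\qquad R_dF=(2\Lambda)^{-1}\int_d^\infty e^{-(z-d)\Lambda}F(z)\,dz .$$
The *reflection operator* is the causal operator $\rho(d)=-R_dZE_d$. For $z,z'<d$,
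$$G(z,z')=G_0(z,z')+e^{-(d-z)\Lambda}\rho(d)\,e^{-(d-z')\Lambda}(2\Lambda)^{-1},\tag{4}$$
and $\rho(z)=e^{-(d-z)\Lambda}\rho(d)e^{-(d-z)\Lambda}$.

The operator $\rho(d)$ is small on $L^2(\mathbb R^n)$. Indeed, $E_d$ is bounded on $L^2$. By Taylor's formula, $W=(z-d)W_1$ with $W_1:L^2\to H^{-1}$ small. By (1), the function $f(z)=\Lambda^{-1}(z-d)_+e^{-(z-d)\Lambda}$ satisfies $\langle\zeta\rangle\|f\|_{L^2}+\|f'\|_{L^2}\le C$, so $R_d\circ(z-d)$ is bounded from $H^{-1}$ to $L^2$. We take all media small enough that $\|W\|\le\frac14$ and $\|\rho(d)\|\le\frac14$.

Now add a small screen $Q$ supported in a compact subinterval of $c<z<d$. The resolvent identity
$$G_{W+Q}=G-GQ(1+GQ)^{-1}G\tag{5}$$
and (4) give
$$\rho_{W+Q}(c)=\rho(c)-\mathcal R\,Q(1+GQ)^{-1}\mathcal E,\tag{6}$$
where
$$(\mathcal E\phi)(z)=(1+\rho(z))e^{-(z-c)\Lambda}\phi,\qquad \mathcal RF=\int_c^d e^{-(z-c)\Lambda}(1+\rho(z))(2\Lambda)^{-1}F(z)\,dz.$$

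The next lemma is needed only for (H2). It is proved in Section 6.

**Lemma 3.** *Let $W_\eta$ be of kind (H2), with $\eta$ small. There is a causal multiplier $H_\eta(\zeta,z)$, supported in $1\le z\le2$ and preserving real functions, with the following properties.*

- *$H_\eta\to0$ uniformly as $\eta\to0$.*
- *$|\partial_z^jH_\eta|\le C^{j+1}(j!)^{20}$, uniformly in $\eta$ and $\zeta$.*
- *The retarded operators of $\Box+W_\eta$ and $\Box+H_\eta$ have the same kernel on $\{z,z'<1\}$.*

By (5), the last property persists when a small screen in $\{z\le\frac12\}$ is added. In proving Theorem 2 we therefore replace a perturbation of kind (H2) by $H_\eta$.

## 3. Oscillations that produce no high-frequency echo

The layers are indexed by $k\ge k_0$, with $k_0$ large. All constants are independent of $k$, $k_0$ and small $\eta$. Put $\ell=10n+6$ and
$$J_k=\lfloor k^{\log k}\rfloor,\qquad N_k=e^{k^2},\qquad\lambda_k=e^{k^\ell},\qquad\delta_k=e^{-k^{\ell+1/2}},\qquad\varepsilon_k=\lambda_k^2\,\delta_k^{1/(n+2)}.$$
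For each fixed $C$, as $k\to\infty$,
$$J_k^CN_{k-1}\ll N_k,\quad N_{k+1}^C=\lambda_k^{o(1)},\quad\lambda_{k+1}=\lambda_k^{1+o(1)},\quad\delta_{k+1}=\delta_k\lambda_k^{-o(1)},\quad\varepsilon_k\ll\lambda_k^{-C}.\tag{7}$$
A quantity is *negligible* if it is $O(e^{-k^b})$ for every $b$. For example, $\exp(-k^{-C}J_k^{1/C})$ is negligible. A negligible quantity remains so after multiplication by $\lambda_k^C$.

**Amplitudes.** A *$k$-cutoff* is a function supported in a fixed compact set and satisfying $|\partial^\nu\chi|\le k^{C(|\nu|+1)}(\nu!)^2$. All our cutoffs are built from translates and dilates of fixed Gevrey functions. Integration by parts gives
$$|\hat\chi(\kappa)|\le k^C\exp(-k^{-C}|\kappa|^{1/2}).$$
So for $j\le k$, discarding the frequencies above $J_k$ changes a $j$-cutoff negligibly in every $C^s$. An *amplitude of level $k$* is a $k$-cutoff on $\mathbb R^{n+1}$ times $e^{i\kappa\cdot(y,z)}$, where $|\kappa|\le J_kN_k$.

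**Carriers.** The *base frequencies of level $k$* are
$$\mu=\lambda_ke^{lk^3},\qquad l=1,\dots,k^{10n+1}.$$
They are smaller than $\lambda_{k+1}e^{-k^3}$. To each one we will attach a unit vector $\omega_\mu\in\mathbb R^{n-1}$, and hence a null direction $(1,\omega_\mu)$ and a phase $\varphi_\mu=\mu(t-\omega_\mu\cdot x)$. A *carrier of level $k$* is $\exp(i\sum_\mu M_\mu\varphi_\mu)$, where $\mu$ runs over level $k$ and the $M_\mu$ are integers with $|M_\mu|\le e^{k^3/2}$.

**Layers.** Let $I_k$ be the middle third of $[\frac1{k+1},\frac1k]$. A *layer of level $k$* is a function $w_k$, supported in $\Omega(L+2)\times I_k$, which is a linear combination of products of an amplitude and a carrier of level $k$. We require the absolute values of the coefficients to sum to at most $\varepsilon_k$. Then
$$\|w_k\|_{C^s}\le C_s\,\varepsilon_k\lambda_k^{2s+1},\tag{8}$$
which is summable in $k$ for every $s$.

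A *$k$-medium* is a hidden perturbation plus $\sum_{k_0\le j<k}Q[w_j]$, where $w_j$ is a layer of level $j$. Let $\Pi_k$ be the multiplier $1_{|\zeta|\le N_k}$.

**Lemma 4.** *For every $k$-medium, and every choice of the vectors $\omega_\mu$, the norm $\|\rho(1/k)-\Pi_k\rho(1/k)\Pi_k\|$ is negligible.*

The medium contains frequencies far above $N_k$. The lemma says that its echo essentially does not.

*Proof.* Write $J=J_k$ and $d=1/k$. Say that an operator *has shifts in* a compact set $\Sigma$ if it enlarges Fourier supports by at most adding $\Sigma$.

*Step 1: the shifts of $Z$.* Discard the frequencies above $J$ in all cutoffs and in the hidden coefficients. For $H_\eta$, do this in $z$ only. This changes $W:L^2\to H^{-1}$ negligibly. Then truncate the Neumann series for $Z$ after $J$ terms. The resulting operator $\tilde Z$ differs negligibly from $Z$. Its shifts have the form $v+e$, where
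$$v=\sum_\mu M_\mu\,d\varphi_\mu,\qquad|e|\le CJ^2N_{k-1},$$
and $M_\mu$ is an integer with $|M_\mu|\le2Je^{j^3/2}$ when $\mu$ has level $j$.

If $v\neq0$, let $\mu$ be the largest base frequency with $M_\mu\ne0$, and let $j$ be its level. If $\lambda_{j+1}\le N_{k-1}$, then $|v|\le CJN_{k-1}$. Otherwise $(j+1)^\ell>(k-1)^2$, so $e^{j^3/2}$ exceeds every fixed power of $J$. The spacing of the base frequencies then gives
$$|v-M_\mu\,d\varphi_\mu|\le CJe^{-j^3/2}\mu\le J^{-4}\mu.$$
The covector $d\varphi_\mu$ is null, and $v$ has no $\sigma$-component. In both cases, therefore, every shift $(\tau,\xi,\sigma)$ satisfies
$$|\sigma|\le K,\qquad|\tau|\le(1+J^{-3})|\xi|+K,\qquad K:=J^3N_{k-1}.\tag{9}$$

*Step 2: incoming and returning frequencies.* Choose a $k$-cutoff $\psi(z)$ that equals $1$ near the support of $W$ and is supported in $z-d\ge1/(6k^2)$. Then $\rho(d)=-(R_d\psi)Z(\psi E_d)$. On the support of $\psi$,
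$$\alpha^je^{-(z-d)\alpha}\le j!\,(12k^2)^je^{-\alpha/(12k^2)}.$$
Hence the Fourier transform in $z$ of $\psi(z)e^{-(z-d)\Lambda}$ is bounded by
$$k^C\exp\big(-k^{-C}(\alpha+|\sigma+\beta|^{1/2})\big).$$
By (1), also $|\Lambda|^{-1}\langle(\zeta,\sigma)\rangle\le C(\alpha+|\sigma-\beta|)$.

It follows that $\psi E_d:L^2\to L^2$ and $R_d\psi:H^{-1}\to L^2$ have norms at most $k^C$. With negligible error we may restrict the output frequencies $(\zeta,\sigma)$ of $\psi E_d$, and the input frequencies $(\zeta',\sigma')$ of $R_d\psi$, to
$$\alpha\le J,\quad|\sigma+\beta|\le J,\qquad\qquad\alpha'\le J,\quad|\sigma'-\beta'|\le J.$$

*Step 3: only low frequencies remain.* Suppose two such frequencies differ by a shift satisfying (9). When $\alpha\le J$, the identities before (1) give
$$|\tau|\le J|\beta|,\qquad|\xi|\le(1-\tfrac12J^{-2})|\tau|+J.$$
Put $S=|\tau|+|\tau'|$. If $\tau\tau'\ge0$, then $\beta\beta'\ge0$, and
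$$S\le J|\beta+\beta'|\le J(K+2J).$$
If $\tau\tau'<0$, then
$$S=|\tau'-\tau|\le(1+J^{-3})\big((1-\tfrac12J^{-2})S+2J\big)+K,$$
so $S\le CJ^2K$. In both cases $|\zeta|,|\zeta'|\le CJ^5N_{k-1}<N_k$. Thus $\rho(d)$ differs negligibly from an operator $F$ with $F=\Pi_kF\Pi_k$. ∎

## 4. The correction step

Put $\Omega_k=\Omega(L+1/k)$.

**Proposition 5.** *Let $k\ge k_0$, with $k_0$ sufficiently large. Let $W^\pm$ be $k$-media, real in type (P), whose reflection operators satisfy*
$$|\rho^+(1/k)-\rho^-(1/k)|_{\Omega_k}\le\delta_k.\tag{10}$$
*One can choose the vectors $\omega_\mu$ of level $k$, and layers $w^\pm$ of level $k$, so that the media $W^\pm+Q[w^\pm]$ satisfy (10) with $k+1$ in place of $k$. The layers are real in types (P) and (A), and $w^-=0$ in type (C).*

Throughout the proof we omit the index $k$ from $J,N,\lambda,\delta,\varepsilon,I$. We write
$$c=\tfrac1{k+1},\qquad d=\tfrac1k,\qquad\rho=\rho^-,\qquad D=\rho^+-\rho^-.$$
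The operators $G,\mathcal E,\mathcal R$ are those of $W^-$. We use them only near $z\in I$. So we tacitly multiply them by a $k$-cutoff in $z$ that equals $1$ near $I$ and is supported at distance at least $1/(6k^2)$ from $c$ and $d$.

By (1) and (4), the operators $\mathcal E:L^2\to L^2$ and $G,\mathcal R:H^{-1}\to L^2$ then have norms at most $k^C$. By Lemma 4, replacing $\rho^\pm(d)$ by $\Pi_k\rho^\pm(d)\Pi_k$ changes them negligibly. We call this replacement *truncation*.

### 4.1. A nonlocal correction

Choose a real $k$-cutoff $\chi_I(z)$, supported in the middle half of $I$, with $\int\chi_I^2=1$. Define causal operators from $L^2(\mathbb R^n)$ to $H^{-1}(\mathbb R^n)$ by
$$V_0(z)=2\Lambda(1+\rho(z))^{-1}D(z)(1+\rho(z))^{-1},\qquad V(z)=\chi_I(z)^2V_0(z).$$
The definitions of $\mathcal E$ and $\mathcal R$ give
$$\mathcal RV\mathcal E=\int\chi_I(z)^2e^{-(z-c)\Lambda}D(z)e^{-(z-c)\Lambda}\,dz=D(c).$$

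Choose $O(k^{5n})$ real $k$-cutoffs $\chi_j(y)$, supported in cubes $C_j\subset\Omega_k$ of side $k^{-5}$, such that $\chi=\sum\chi_j^2$ equals $1$ near $\overline{\Omega}_{k+1}$. By causality,
$$|D(c)-\mathcal R\,\chi V\chi\,\mathcal E|_{\Omega_{k+1}}=0.\tag{11}$$

We next approximate $\chi V\chi$ by a finite sum. Let $\tilde V_0$ be obtained from $V_0$ by truncation. It differs negligibly from $V_0$, and $\tilde V_0=\Pi_k\tilde V_0\Pi_k$. It extends holomorphically in $z$ to distance $1/(10N)$ from $I$, with $L^2$ norm at most $CN$. On bounded sets its kernel therefore satisfies
$$|\partial^\nu\tilde V_0(y,y',z)|\le N^C(CN)^{|\nu|}\nu!.$$

Expand $\chi_j(y)\chi_{j'}(y')\chi_I(z)\tilde V_0(y,y',z)$ in products of sines and cosines on $C_j\times C_{j'}\times I$. The coefficient at frequency $\kappa$ is at most $N^C\exp(-C^{-1}|\kappa/N|^{1/2})$. So the terms with $|\kappa|>JN$ can be discarded with negligible error. In the remaining coefficients replace $\tilde V_0$ by $V_0$, again with negligible error. Finally multiply once more by $\chi_j(y)\chi_{j'}(y')\chi_I(z)$, and sum over $j,j'$.

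The result is a kernel
$$V^\sharp(y,y',z)=\sum_\nu c_\nu\,a_\nu(y,z)\,b_\nu(y')$$
with at most $N^C$ terms, such that
$$\|\mathcal R(V^\sharp-\chi V\chi)\mathcal E\|\ \text{ is negligible}.\tag{12}$$
The functions $a_\nu,b_\nu$ are real. Each is a $k$-cutoff times sines and cosines of frequency at most $JN$. They are supported over a pair of cubes $C_j,C_{j'}$, respectively.

We claim that
$$|c_\nu|\le N^C\delta.\tag{13}$$
By (3) and (10), the operator $F=(1+\rho(z))^{-1}D(z)(1+\rho(z))^{-1}$ satisfies $|F|_{\Omega_k}\le2\delta$. Let $f,g\in C_c^\infty(\Omega_k)$, and let $\Lambda^{\mathsf T}$ be the transpose of $\Lambda$. Then $Ff$ is supported in the future of $\operatorname{supp}f$, and $\Lambda^{\mathsf T}g$ in the past of $\operatorname{supp}g$. Their pairing involves only $\Omega_k$. Hence $|\int g\,V_0(z)f|\le C\delta\|f\|_0\|g\|_1$, which proves (13).

In type (P) the $c_\nu$ are real. In type (A), split each term into two, so that each $c_\nu$ is real or purely imaginary. Delete the terms with $c_\nu=0$.

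### 4.2. Broken light rays

Consider a pair of cubes that still occurs. The operator $V_0(z)$ contains the factor $e^{-(d-z)\Lambda}$, and its other factors are causal. By (2), the set $C_j-C_{j'}$ contains a future-directed vector $y_*$ of Minkowski length at least $1/(4k^2)$. Also $|y_*|\le C$.

Take the $n$ null vectors $(1,\omega)$ for which the $\omega$ are the vertices of a regular simplex in the unit sphere of $\mathbb R^{n-1}$. Apply the Lorentz boost that takes the time axis to the direction of $y_*$. This boost and its inverse have norm $O(k^2)$. Normalize the images to null vectors $\theta_1,\dots,\theta_n$ with time component $1$. They have three properties:

- their positive cone contains the ball of radius $k^{-4}/C$ about $y_*$;
- their Minkowski products satisfy $k^{-4}/C\le|\langle\theta_l,\theta_{l'}\rangle|\le2$ for $l\ne l'$;
- $\Theta:=|\det(\theta_1,\dots,\theta_n)|$ lies between $k^{-C}$ and $C$.

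Set $\theta_{n+1}=\theta_1$ and $X_l=\theta_l\cdot\partial_y$. The inverse
$$X_l^{-1}u(y,z)=\int_0^\infty u(y-s\theta_l,z)\,ds$$
is bounded on every weighted $H^s$.

Assign a length $m\in\{n,n+1\}$ to each term $\nu$. In types (P) and (C), take $m=n$. In type (A), take $m$ odd if $c_\nu$ is real, and even if $c_\nu$ is imaginary.

Let $\chi_*$ be a real $k$-cutoff supported in $\Omega(L+2)\times I$ and equal to $1$ on $\Omega(L+1)\times\operatorname{supp}\chi_I$. For the term $\nu$, put
$$f_0=b_\nu\chi_*,\qquad f_1=\dots=f_{m-1}=\chi_*,\qquad f_m=a_\nu.$$
If $m=n+1$, multiply $f_n$ also by a real $k$-cutoff in $t$ with integral $1$. Choose it supported in the time interval of length $k^{-5}$ immediately before $C_j$. Then
$$f_mX_m^{-1}f_{m-1}\cdots X_1^{-1}f_0\ \text{ has kernel }\ \Theta^{-1}a_\nu(y,z)b_\nu(y'),\qquad f_0X_1^{-1}f_1\cdots X_m^{-1}f_m=0.\tag{14}$$

To see this, note that $X_n^{-1}\cdots X_1^{-1}$ is convolution with $\Theta^{-1}$ times the indicator function of the cone. All relevant differences of points lie within $Ck^{-5}$ of $y_*$, and hence inside the cone. The intermediate points lie in $\Omega_k$, where $\chi_*=1$. If $m=n+1$, the last integration contributes the integral of the time cutoff, which is $1$. The second operator in (14) vanishes because $C_{j'}$ is strictly earlier than $C_j$.

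### 4.3. The layers

Group the terms according to $(j,j',m)$. There are $O(k^{10n})$ groups. Give each group its own $m$ base frequencies $\mu_1,\dots,\mu_m$ of level $k$, and attach to them the directions $\theta_1,\dots,\theta_m$. Give the terms in a group distinct odd positive integers $M_\nu\le N^C$.

For a term $\nu$, put
$$\phi_l=M_\nu\varphi_{\mu_l}\quad(1\le l\le m),\qquad\phi_0=\phi_{m+1}=0,\qquad\tau_l=\partial_t\phi_l.$$
Thus $\tau_l=\lambda^{1+o(1)}$ for $1\le l\le m$. The *vertices* of the term are
$$v_{\nu,l}=e_{\nu,l}\,f_l\,e^{i(\phi_{l+1}-\phi_l)},\qquad l=0,\dots,m.$$
We call $l$ the *position* of the vertex. The constants $e_{\nu,l}$ have equal modulus, and their product $e_\nu$ is chosen as follows.

Let $\kappa_\nu=\Theta^{-1}\prod_{l=1}^m(2\tau_l)^{-1}$ in types (P) and (C). In type (A), multiply this by $\prod_{l=0}^m(\tau_l+\tau_{l+1})$. Choose $e_\nu$ with $|e_\nu|\le|c_\nu|/\kappa_\nu$ such that
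$$c_\nu=\begin{cases}4\kappa_\nu\operatorname{Re}(i^me_\nu)&\text{in type (P)},\\-4\,i^{1-m}\kappa_\nu\operatorname{Im}e_\nu&\text{in type (A)},\\ i^m\kappa_\nu e_\nu&\text{in type (C)}.\end{cases}\tag{15}$$
In type (A) this is possible because of the parity of $m$. By (13),
$$|e_{\nu,l}|\le\big(\delta\lambda^{m+o(1)}\big)^{1/(m+1)}.\tag{16}$$

In types (P) and (A), let
$$w^+=\sum_{\nu,l}(v_{\nu,l}+\overline{v_{\nu,l}}).$$
Let $w^-$ be the same sum with the signs of all *final* vertices, those with $l=m$, reversed. In type (C), let $w^+=\sum v_{\nu,l}$ and $w^-=0$. By (16) and (7), these are layers of level $k$.

### 4.4. The effect of the layers

Let $\Phi^\pm(w)$ denote the operator $\mathcal RQ[w](1+GQ[w])^{-1}\mathcal E$ formed with the medium $W^\pm$. Put $\Psi=\Phi^-(w^+)-\Phi^-(w^-)$.

**Lemma 6.** $\ \|\Psi-\mathcal RV^\sharp\mathcal E\|\le\delta\lambda^{-1+o(1)}$.

*Proof.* Write $\Pi'=\Pi_{k+1}$. By (6), $\Psi$ is a difference of the reflection operators at $c$ of two $(k+1)$-media. By Lemma 4, $\Psi-\Pi'\Psi\Pi'$ is negligible.

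The same holds for $\mathcal RV^\sharp\mathcal E$. Indeed, after truncation $\mathcal E$ and $\mathcal R$ commute with $\Pi'$, and the Fourier transforms of $e^{-t}a_\nu$ and $e^tb_\nu$ are negligible beyond $N_{k+1}$. So it suffices to estimate the difference between two copies of $\Pi'$.

Expand $\Psi$ by the Neumann series into monomials in the vertices and their conjugates. The monomials of degree at least $n+3$ contribute at most
$$(\varepsilon\lambda^C)^{n+3}\le\delta\lambda^{-1}.$$
There are only $\lambda^{o(1)}$ other monomials, so we can treat them one at a time. We apply truncation in each of them. In types (P) and (A), only monomials with an odd number of final vertices survive in $\Psi$, and these are doubled.

*Step 1: monomials with nonzero total phase.* The total phase is $\sum M_\mu\varphi_\mu$, with integers $|M_\mu|\le N^C$. If some $M_\mu\ne0$, the spacing of the base frequencies shows that its time frequency has modulus at least $\lambda$. Up to negligible errors, the amplitudes and the truncated reflection operators shift $\zeta$ by at most $CJN$ in total. Since $N_{k+1}\ll\lambda$, such a monomial is negligible between two copies of $\Pi'$.

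*Step 2: monomials with zero total phase.* Fix a group, and let $n_l$ be the number of factors from that group in position $l$. The coefficient of $\varphi_{\mu_l}$ in the total phase is a sum of $n_{l-1}+n_l$ odd integers, and it vanishes. Therefore $n_0,\dots,n_m$ all have the same parity.

In types (P) and (A), some group has $n_m$ odd, so all positions of that group occur. In type (C), the vanishing says that the sums of the positive integers $M_\nu$ in positions $l-1$ and $l$ are equal. So again all positions of some group occur.

By (16), one factor in each of these positions contributes a constant of size at most $\delta\lambda^C$. If the monomial has any further factor, its norm is at most $\delta\varepsilon\lambda^C\le\delta\lambda^{-1}$.

Otherwise there is exactly one factor in each position. Since the $M_\nu$ are distinct and the total phase vanishes, the factors belong to a single term $\nu$. Moreover, either all of them are conjugated or none is.

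*Step 3: estimates for the individual operators.* Fix such a $\nu$, and factor out the constant $e_\nu$ or $\bar e_\nu$. Say that an operator has *size* $\lambda^r$ if, for each $s\ge0$, it maps some $H^{s'}$ to $H^s$ with norm at most $\lambda^{r+o(1)}$, where $s'$ is independent of $k$. The truncated operator $\mathcal E\Pi'$ has size $1$, and $\mathcal R$ is bounded on $L^2$.

After the vertices with positions in a set $S$ have acted, the accumulated phase is
$$\psi_S=\pm\sum_{l=1}^m\big(1_S(l-1)-1_S(l)\big)\phi_l.$$
Here the minus sign belongs to the conjugated case. If $S$ is a nonempty proper subset of $\{0,\dots,m\}$, then $|d\psi_S|=\lambda^{1+o(1)}$. Write $\psi=\psi_S$ and $G_\psi=e^{-i\psi}G_0e^{i\psi}$. We need five facts.

1. *$G_\psi$ has size $\lambda^{-1}$.* Its symbol is $1/p(d\psi+\Xi)$, and $|p(d\psi+\Xi)|\ge\langle d\psi+\Xi\rangle\ge|d\psi|/(2\langle\Xi\rangle)$.

2. *If $\psi=\pm\phi_l$, then $G_\psi-(\pm2i\tau_l)^{-1}X_l^{-1}$ has size $\lambda^{-2}$.* In this case $e^{-i\psi}\Box e^{i\psi}=\pm2i\tau_lX_l+\Box$. So the difference equals $-G_\psi\Box(\pm2i\tau_lX_l)^{-1}$.

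3. *If $\psi$ involves two non-parallel directions, then $G_\psi$ has size $\lambda^{-2}$.* Collect the parallel terms of $\psi$. The nonzero coefficients have modulus at least $\lambda$, and any two moduli differ by a factor of at least $e^{k^3}/4$. The product of the two largest thus dominates the Minkowski square, and $|\langle d\psi,d\psi\rangle|\ge\lambda^2k^{-4}/C$. Now $e^{-i\psi}\Box e^{i\psi}=\langle d\psi,d\psi\rangle+Y$ with $Y$ of size $\lambda$. Hence $G_\psi=\langle d\psi,d\psi\rangle^{-1}(1-G_\psi Y)$.

4. *After truncation, $e^{-i\psi}(G-G_0)e^{i\psi}$ has size $\lambda^{-2}$.* Indeed, $G-G_0=(G-G_0)\Pi_k$ maps $L^2$ to each $H^s$ with norm $\lambda^{o(1)}$. Also $\|\Pi_k(e^{i\psi}u)\|_0\le C_{s'}\lambda^{-s'}\|u\|_{s'}$ for every $s'\ge0$.

5. *Vertices.* Remove the phases and constants. In types (P) and (C), a vertex is multiplication by $f_l$. In type (A), suppose that a vertex changes the phase from $\psi$ to $\psi'$ through the linear part of $Q$. It then acts as $-(\partial_t\psi+\partial_t\psi')f_l$ plus an operator of size $1$. Two vertices joined by the term $-w^2$ have size $1$ together.

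*Step 4: only one ordering contributes.* We have $\kappa_\nu=\lambda^{-m+o(1)}$ in types (P) and (C), and $\kappa_\nu=\lambda^{1+o(1)}$ in type (A). By facts 1, 4 and 5, every ordering of the vertices has size at most $\kappa_\nu$. Since $|e_\nu|\kappa_\nu\le\delta\lambda^{o(1)}$, we may discard anything that gains a further factor $\lambda^{-1}$.

This removes all terms containing $G-G_0$ or $-w^2$. It also removes every ordering in which some $\psi_S$ involves two non-parallel directions.

Consider an ordering that remains. Consecutive directions $\theta_l,\theta_{l+1}$ are not parallel, so the first and last vertices must have positions $0$ and $m$, in some order. Every intermediate set $S$ therefore contains exactly one of $0$ and $m$. It follows that $\psi_S$ has an odd number of nonzero terms. No three of the directions are parallel, so $\psi_S$ has exactly one term. The ordering is thus $0,1,\dots,m$ or its reverse.

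By fact 2 and (14), the leading part of the reverse ordering vanishes. In the forward ordering, the Neumann series contributes the sign $(-1)^m$. By facts 2 and 5 and (14), the leading part has kernel $a_\nu(y,z)b_\nu(y')$ times the following constant.

| Type | Unconjugated vertices | Conjugated vertices |
|---|---|---|
| (P) | $i^m\kappa_\nu e_\nu$ | $(-i)^m\kappa_\nu\bar e_\nu$ |
| (A) | $-i^{-m}\kappa_\nu e_\nu$ | $i^{-m}\kappa_\nu\bar e_\nu$ |
| (C) | $i^m\kappa_\nu e_\nu$ | absent |

Add the two columns, and double the result in types (P) and (A). By (15) this gives $c_\nu$. Summing over $\nu$ proves the lemma. ∎

*Proof of Proposition 5.* By (6), the new difference of the reflection operators at $c$ is
$$\big(D(c)-\Psi\big)-\big(\Phi^+(w^+)-\Phi^-(w^+)\big).$$
By (11), (12) and Lemma 6, the first bracket has $\Omega_{k+1}$-seminorm at most $\delta\lambda^{-1+o(1)}$.

For the second bracket, note that $\mathcal E,G,\mathcal R$ depend on the old medium only through its reflection operator at $d$, and they do so affinely. Change them one at a time, using the resolvent identity for $G$. This writes the bracket as a sum of three terms $F\,D(d)\,F'$. Here $F,F'$ are causal operators on $L^2(\mathbb R^n)$, and each term contains a factor $Q[w^+]$, so $\|F\|\|F'\|\le\varepsilon\lambda^C$. By (3) and (10), the seminorm of this bracket is at most $\delta\varepsilon\lambda^C$.

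By (7), the total is at most $\delta_k\lambda_k^{-1+o(1)}\le\delta_{k+1}$. ∎

## 5. Proofs of the theorems

*Proof of Theorem 2.* Choose $k_0$ so large that Proposition 5 applies. By (8), we may also assume that every sum of layers of levels $k\ge k_0$, one per level, is as small as required in $C^{\max(s,3)}$. Then take $\eta$ so small that the hidden perturbations alone satisfy (10) with $k=k_0$.

Proposition 5 now produces layers $w_k^\pm$ for all $k\ge k_0$. By (8), the series $w^\pm=\sum_kw_k^\pm$ converge in $C^\infty$. The layers have disjoint supports, so $Q[w^\pm]=\sum_kQ[w_k^\pm]$.

The retarded operators $G_k^\pm$ of the $k$-media converge in norm to those of the limiting media. Let $f,g\in C_c^\infty(\mathcal U)$. By (3), (4) and (10),
$$\Big|\int g\,(G_k^+-G_k^-)f\Big|\le C_{f,g}\,\delta_k\longrightarrow0.$$
Hence the limiting operators have the same source-to-solution map on $\mathcal U$. ∎

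*Proof of Theorem 1.* After a dilation and a translation, we may assume that $T>20$, that $\overline B\subset\{z<0\}$, and that $(x,z)=(0,-1)$ lies in $B$. Then the segment
$$\Gamma=\{t=T/2,\ x=0,\ 3\le z\le4\}$$
lies in the interior of $\mathbb D$. Take $L$ so large that $\overline\mho\subset\mathcal U$.

**Parts (a)–(c).** Let $h_0\not\equiv0$ be a real Gevrey function with compact support in $\mathbb D\cap\{z>1\}$.

For (a), use type (A) with $W_\eta^+=0$ and $W_\eta^-=Q[\eta h_0]$. This gives
$$A_+=iw^+dt,\qquad A_-=i(w^-+\eta h_0)\,dt.$$
On $\mathbb D\cap\{z>1\}$ the first connection is flat and the second is not, so they are not gauge equivalent. For higher rank, multiply both by the identity matrix.

For (b), use type (P) with $W_\eta^+=0$ and $W_\eta^-=\eta h_0$. For (c), use type (C) with $W_\eta^+=\eta h_0$ and $W_\eta^-=0$.

**Part (d).** We absorb real potentials into conformal factors by the standard Liouville substitution.

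First choose a real $f_*\in C_c^\infty(\{z<0\})$ such that $G_0f_*=1$ on a neighbourhood $O$ of $\overline{\mathbb D}$. To obtain it, take a bump in $(t,z)$ with integral $2$, placed at an early time. It produces the constant $1$ inside its forward cone. By finite speed of propagation it can be cut off at large $|x|$. Enlarge $L$ so that $\operatorname{supp}f_*\subset\mathcal U$.

Apply type (P) with $W^+_\eta=0$ and $W^-_\eta=\eta h(z)\partial_{x_1}^2$, where $h\not\equiv0$. The resulting operators have the form $P_\pm=-\partial_j\gamma_\pm^{jl}\partial_l+w^\pm$. Here $\gamma_+$ is the Minkowski metric, and
$$\gamma_-=-dt^2+F(z)^2dx_1^2+dx_2^2+\dots+dx_{n-1}^2+dz^2,\qquad F=(1-\eta h)^{-1/2}.$$

Fix $\vartheta\in C_c^\infty(O)$ equal to $1$ near $\overline{\mathbb D}$, and put
$$u_\pm=1+\vartheta\,(G_{P_\pm}f_*-1).$$
These real functions agree on $\mathcal U$ and satisfy $P_\pm u_\pm=0$ near $\overline{\mathbb D}$. By continuous dependence on the coefficients, they are as close to $1$ in $C^\infty$ as we wish.

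Since $1+n\ge3$, there is a unique metric $g_\pm$ conformal to $\gamma_\pm$ with
$$|g_\pm|^{1/2}g_\pm^{jl}=u_\pm^2\gamma_\pm^{jl}.$$
Its causal cones lie inside the Minkowski cones, so it is globally hyperbolic. The two metrics agree on $\mathcal U$.

Near $\overline{\mathbb D}$ we have $|g_\pm|^{1/2}\Box_{g_\pm}v=u_\pm P_\pm(u_\pm v)$. By finite speed of propagation,
$$\mathcal L_{\Box_{g_\pm}}f=u_\pm^{-1}\,\mathcal L_{P_\pm}\big(u_\pm^{-1}|g_\pm|^{1/2}f\big).$$
The right side is the same for both signs.

The metric $g_+$ is conformally flat. The metric $\gamma_-$ is the product of a flat space and a surface of curvature $K=-F''/F$. This curvature vanishes for $z\le3$ but not identically, so $K'\ne0$ at some point of $\Gamma$. There the Schouten tensor $S$ of $\gamma_-$ satisfies
$$\nabla_zS_{tt}-\nabla_tS_{zt}=\frac{K'}{n(n-1)}\ne0.$$
The Cotton tensor is thus nonzero, and $g_-$ is not conformally flat near that point. Curves in the $(t,z)$-plane have the same causal character for $g_-$ as for the Minkowski metric. Hence $\Gamma$ lies in the causal diamond of $g_-$.

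**Dirichlet-to-Neumann maps.** Carry out the constructions for a slightly larger cylinder containing $\overline\mho$, and now let $P_\pm$ denote the two final operators. Choose $B'$ so that $\partial B'$ is at distance greater than $T$ from $B$ and from the spatial supports of all the perturbations. Data on $\partial B'$ then produce the same solution for both operators up to time $T$. Data on $\partial B$ do not reach $\partial B'$ in that time.

Given smooth data on $\partial B$ that vanish near $t=0$, solve the exterior Dirichlet problem for $P_+$. Extend the solution smoothly into $B$ as a function $u$ vanishing for $t\le0$. Then $f=P_+u$ is supported over $\overline B$, and we cut it off just after time $T$. For $t\le T$ we have $u=G_{P_+}f$. The function $G_{P_-}f$ solves the exterior equation for $P_-$ and agrees with $u$ near $[0,T]\times\partial B$. It therefore has the same Dirichlet and Neumann data. ∎

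**Remark (infinite observation time).** The map
$$(s,r,\omega)\mapsto\frac{L\,(\sinh s,\ \omega\sinh r)}{\cosh s+\cosh r}$$
is a conformal diffeomorphism from the static spacetime $\mathbb R\times\mathbb H^n$ onto $\{|t|+|(x,z)|<L\}$. The set $\{z<0\}$ corresponds to $\mathbb R$ times a half-space of $\mathbb H^n$. Take $L$ large. By conformal covariance, the non-uniqueness in (a)–(c) also holds for perturbations of
$$\partial_s^2-\Delta_{\mathbb H^n}-\tfrac{(n-1)^2}4,$$
with sources and observations in that half-space for all time. In this setting every point of spacetime is causally accessible.

## 6. Proof of Lemma 3

Assume $\eta h\le\frac12$. Fix $\zeta$, and put $\Lambda_z=(\Lambda^2-\eta h(z)\xi_1^2)^{1/2}$ with positive real part. The operator $\Box+W_\eta$ becomes $-\partial_z^2+\Lambda_z^2$. This is $(1+i\tau)^2$ plus a nonnegative self-adjoint operator, so its inverse has norm at most $1$ on $L^2(\mathbb R)$.

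Normalize the solution that decays at $+\infty$ so that it equals $e^{-(z-3)\Lambda}+r_0e^{(z-3)\Lambda}$ for $z\le3$. Put $r(\zeta,z)=e^{-2(3-z)\Lambda}r_0$. We claim that, for $z\le2$,
$$|r|\le C\eta\langle\zeta\rangle^3,\qquad|r|\le C\exp(-|\zeta|^{1/20}).\tag{17}$$

Let $v$ be a smooth function that equals $e^{-(z-3)\Lambda}$ for $z\le3$ and a multiple of $e^{-z\Lambda}$ for $z\ge4$. Correcting $v$ by the inverse operator produces the exact solution. Hence
$$|r_0|\le(2\alpha)^{1/2}\,\|(-\partial_z^2+\Lambda_z^2)v\|_{L^2}.\tag{18}$$
The choice $v=e^{-(z-3)\Lambda}$ gives $|r_0|\le C\eta\langle\zeta\rangle^3$, and hence the first bound in (17). Since $|r|\le e^{-2\alpha}|r_0|$, it also gives the second bound when $\zeta$ is bounded or $\alpha\ge|\zeta|^{1/20}$.

Now suppose that $R=|\zeta|$ is large and $\alpha<R^{1/20}$. By (1),
$$\operatorname{Re}\Lambda_z^2\le\operatorname{Re}\Lambda^2=2\alpha^2-|\Lambda|^2\le-R^{19/10}/C.$$
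We use the classical truncated WKB iteration
$$m_0=\Lambda_z,\qquad m_{j+1}=\Lambda_z\big(1+m_j'/\Lambda_z^2\big)^{1/2},$$
up to the index $M=\lfloor R^{3/20}\rfloor$. Primes denote derivatives in $z$.

At a fixed point $z_0$, put
$$|f|_j=\sum_{l\le j}|f^{(l)}(z_0)|\,\frac{R^{-l/4}}{l!}.$$
These seminorms are submultiplicative, and $|f'|_{j-1}\le jR^{1/4}|f|_j$. Since $h$ is Gevrey and $M\ll R^{1/4}$,
$$|h-h(z_0)|_{M+2}\le CR^{-1/4},\qquad|h'|_{M+1}\le C.$$
Thus $\Lambda_z^2/\Lambda_{z_0}^2=1+o(1)$ in $|\cdot|_{M+2}$. The binomial series gives
$$|\Lambda_z^{-1}|_{M+2}\le CR^{-19/20},\qquad|m_1-m_0|_{M+1}\le CR^{1/10}.$$
By induction on $j$, the quotient $m_j'/\Lambda_z^2$ remains small, and
$$|m_{j+1}-m_j|_{M+1-j}\le CR^{-19/20}MR^{1/4}\,|m_j-m_{j-1}|_{M+2-j}\le e^{-1}|m_j-m_{j-1}|_{M+2-j}.$$

Outside $[3,4]$ all the $m_j$ equal $\Lambda$. So $v=\exp(-\int_3^zm_M)$ is admissible in (18). It satisfies $|v|\le\exp(CR^{1/10})$ on $[3,4]$, and
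$$(-\partial_z^2+\Lambda_z^2)v=(m_M-m_{M-1})'\,v.$$
Therefore $|r_0|\le R^C\exp(CR^{1/10}-M)$, which completes the proof of (17).

Choose a real Gevrey function $\chi(z)$ that equals $1$ for $z\le1$ and $0$ for $z\ge2$. Define
$$H_\eta=\frac{(\chi''+2\Lambda\chi')\,r}{1+\chi r}.$$
By (17), $r$ and $\Lambda r$ tend to zero uniformly on $z\le2$ as $\eta\to0$, and so does $H_\eta$.

Since $\partial_zr=2\Lambda r$, the second bound in (17) gives $|\partial_z^jr|+|\partial_z^j(\Lambda r)|\le C^{j+1}(j!)^{20}$. Bounds of this form are preserved under products, and under inversion of a function bounded away from zero. This proves the derivative bounds for $H_\eta$.

The function $e^{-z\Lambda}(1+\chi r)$ solves $(-\partial_z^2+\Lambda^2+H_\eta)u=0$ and decays at $+\infty$. For $z\le1$ it is proportional to the decaying solution for $W_\eta$. The two Green kernels therefore agree on $\{z,z'<1\}$.

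Finally, $r(\cdot,z)$ is the symbol of $2\Lambda\,(G_{\Box+W_\eta}-G_0)(z,z)$. The operator $\Box+W_\eta$ has real coefficients and propagation speed at most $1$. So $r$ is causal and preserves real functions. By the Neumann series for $(1+\chi r)^{-1}$, the same holds for $H_\eta$. ∎
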